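\documentclass[11pt]{article}
\usepackage[width=16cm,top=3cm,bottom=3cm]{geometry}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=\textup{(\roman*)},itemsep=2pt}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\DT}{\mathbb{T}}
\newcommand{\J}{\mathbb{J}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\sss}{\mathtt{s}}
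\newcommand{\ttt}{\mathtt{t}}
\newcommand{\mm}{\mathtt{m}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\del}{\partial}
\newcommand{\delbar}{\bar\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Dual pairs and the generalized K\"ahler potential\\ without integrability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\'Alvarez, Gualtieri and Jiang describe a generalized K\"ahler metric as a Lagrangian submanifold of the real locus of a holomorphic symplectic manifold of quadruple dimension, provided that the two underlying real Poisson structures are integrable. We remove this hypothesis, and we show that the correspondence is one-to-one. In general the holomorphic object is an \'etale stack, and it has a canonical model as a germ of manifold along the Lagrangian.

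We then classify the holomorphic object locally. As a result, near any point of any generalized K\"ahler manifold, the metric and both complex structures are given by explicit formulae in two germs of holomorphic Poisson structures and one real function. The Poisson germs are invariants, every pair of them occurs, and the function is subject only to an open condition on its Hessian. Finally, we show that the integrability hypothesis is a real restriction: there are generalized K\"ahler structures on $\C P^3$ for which it fails on every neighbourhood of a point.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Generalized K\"ahler geometry was found by Gates, Hull and Ro\v{c}ek \cite{GHR} in their study of sigma models with $N=(2,2)$ supersymmetry. It consists of a Riemannian metric $g$ on a manifold $M$ and two orthogonal complex structures $I_\pm$, whose Hermitian forms $\omega_\pm=g(I_\pm\cdot,\cdot)$ obey
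\begin{equation}\label{eq:gk}
d^c_+\omega_+=-d^c_-\omega_-=H,\qquad dH=0.
\end{equation}
We write $X_\pm=(M,I_\pm)$ and $n=\dim_\C X_\pm$. The sigma model predicts that the general local solution of \eqref{eq:gk} depends on holomorphic data and on one real function, as a K\"ahler metric does. The difficulty in proving this comes from the real Poisson structures
\[
\pi_A=\tfrac12(I_+-I_-)g^{-1},\qquad \pi_B=\tfrac12(I_++I_-)g^{-1},
\]
whose ranks may jump.

Lindstr\"om, Ro\v{c}ek, von Unge and Zabzine \cite{LRUZ} found the local solution where both ranks are constant. Bischoff, Gualtieri and Zabzine \cite{BGZ} treated the case in which $\pi_B$ is invertible, by extending Donaldson's description \cite{Don} of K\"ahler metrics as Lagrangian submanifolds. The most general result is due to \'Alvarez, Gualtieri and Jiang \cite[Theorems 3.20 and 4.2]{AGJ}. If $\pi_A$ and $\pi_B$ integrate to Lie groupoids, they construct a holomorphic symplectic manifold $\cC$ of dimension $4n$, which is a double bimodule for four symplectic double groupoids, and they recover the metric from a Lagrangian bisection of its real locus $\cS$.

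Two problems remain. The first is to treat the manifolds for which $\pi_A$ or $\pi_B$ is not integrable. The second is to find the local form of the holomorphic data. The potential in \cite{AGJ} is a generating function for the bisection in an arbitrary real symplectic chart of $\cS$, so it does not by itself give a formula for the general solution of \eqref{eq:gk}. In this paper we solve both problems.

\subsection{Summary of the main theorems}

We keep only the part of the structure in \cite{AGJ} from which $\cC$ is assembled. This is a pair of correspondences
\[
X_+\longleftarrow Z\longrightarrow X_-,\qquad X_+\longleftarrow W\longrightarrow \ol{X}_-,
\]
each of complex dimension $2n$ and equipped with a $(2,0)$-form, which are dual pairs in the sense of Dirac geometry. We call this a \emph{holomorphic square} (Definition~\ref{def:square}). The space $\cC$ is the cyclic fibre product of $Z,W,\ol Z,\ol W$, and $\cS=Z\times_{X_+\times X_-}W$. We allow $Z$ and $W$ to be \'etale stacks, and we call the square \emph{complete} if they are principal bundles for the appropriate stacky groupoids (Definition~\ref{def:complete}). Neither definition refers to a metric.

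\begin{mainthm}\label{thm:A}
For any holomorphic square, $\cC$ is holomorphic symplectic of dimension $4n$ and has an anti-holomorphic involution whose fixed locus $\cS$ is real symplectic. Each positive Lagrangian bisection $\lambda$ of $\cS$ determines a generalized K\"ahler structure, and every generalized K\"ahler manifold arises in this way. More precisely:
\begin{enumerate}
\item The construction is a bijection from isomorphism classes of complete squares with a positive Lagrangian bisection to isomorphism classes of generalized K\"ahler manifolds. The stacks $Z$ and $W$ of such a square are manifolds if and only if $\pi_A$ and $\pi_B$, respectively, are integrable.
\item Consider instead germs along $\lambda$ of squares in which $Z$ and $W$ are Hausdorff manifolds. The construction is an equivalence from the groupoid of such germs to the groupoid of all generalized K\"ahler manifolds.
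\end{enumerate}
\end{mainthm}

To state the local result, let $\sigma$ be a germ of holomorphic Poisson structure at $0\in\C^l$. For small $(z,\zeta)\in\C^l\times\C^l$, there is a unique path $\gamma$ near $0$ with
\begin{equation}\label{eq:karasev}
\dot\gamma^i=\sigma^{ij}(\gamma)\zeta_j,\qquad \int_0^1\gamma(\eps)\,d\eps=z.
\end{equation}
Its endpoints $\sss_\sigma(z,\zeta)=\gamma(0)$ and $\ttt_\sigma(z,\zeta)=\gamma(1)$ are holomorphic functions of $(z,\zeta)$. They are the source and target of Karasev's local symplectic groupoid \cite{Kar}.

Now let $\sigma_A$ and $\sigma_B$ be germs of holomorphic Poisson structures on $\C^l$ and $\C^m$ which vanish at the origin. Let $K$ be a germ of smooth real function, with $dK(0)=0$, of the variables
\[
(z,w,x_+,x_-)\in\C^l\times\C^m\times\C^k\times\C^k=\C^n.
\]
Writing $K_z=\del K/\del z$ and so on, define two maps $\Phi_\pm:(\C^n,0)\to(\C^n,0)$ by
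\begin{equation}\label{eq:Phi}
\begin{aligned}
\Phi_+&=\big(\ttt_{\sigma_A}(z,K_z),\ \ttt_{\sigma_B}(w,-K_w),\ x_+,\ K_{x_+}\big),\\
\Phi_-&=\big(\sss_{\sigma_A}(z,K_z),\ \ol{\sss_{\sigma_B}(w,-K_w)},\ x_-,\ K_{x_-}\big).
\end{aligned}
\end{equation}
If these are local diffeomorphisms, let $I_\pm$ be the pullback of the standard complex structure by $\Phi_\pm$, and put
\begin{equation}\label{eq:metric}
g(u,v)=\tfrac12\big(F(u,I_-v)+F(v,I_-u)\big),\qquad F=\tfrac i2\del\delbar K,
\end{equation}
where $\del$ and $\delbar$ refer to the coordinates $(z,w,x_+,x_-)$. We call $K$ \emph{positive} if $\Phi_\pm$ are local diffeomorphisms and $g$ is positive definite. This is an open condition on the Hessian of $K$ at $0$, and it does not involve $\sigma_A$ or $\sigma_B$.

\begin{mainthm}\label{thm:B}
\leavevmode
\begin{enumerate}
\item If $K$ is positive, then $(g,I_+,I_-)$ is a generalized K\"ahler structure. Positive functions exist for all $\sigma_A$, $\sigma_B$ and $k$.
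\item Every generalized K\"ahler manifold is of this form near each of its points.
\item The integer $k$ and the isomorphism classes of $\sigma_A$ and $\sigma_B$ are invariants of the generalized K\"ahler germ. The integers $l$ and $m$ are the complex dimensions of $\ker(I_+-I_-)$ and $\ker(I_++I_-)$ at the point.
\end{enumerate}
\end{mainthm}

\subsection{Consequences and relation to earlier work}

When $\sigma_A=\sigma_B=0$, the first two entries of $\Phi_+$ are $z,w$ and those of $\Phi_-$ are $z,\bar w$. Theorem~\ref{thm:B} then becomes the theorem of \cite{LRUZ}, with $z$ chiral, $w$ twisted chiral and $x_\pm$ semichiral. The case $m=0$ is that of \cite{BGZ}. In general the only local holomorphic moduli are the two Poisson germs, and they may be chosen independently of each other.

Theorem~\ref{thm:A} defines a generalized K\"ahler class for every generalized K\"ahler manifold, namely the isomorphism class of its complete square. It also shows that the passage from a Lagrangian to a metric needs no groupoid structure. In particular we do not use, and do not develop, a theory of stacky double groupoids.

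Several of our tools are known. The Manin triples, their gauge equivalences, and the fibre product defining $\cC$ come from \cite{Gua,AGJ}. The $2$-form on path space is that of \cite{CaF,BCWZ}, and the stacky groupoids are those of Tseng and Zhu \cite{TZ}. Dirac dual pairs and their construction from sprays are due to Frejlich and M\u{a}rcu\c{t} \cite{FM}, following \cite{CM}. Turning a groupoid into a bimodule by adding a gauge term goes back to \cite{BR} and was used in the complex setting in \cite{BG,BGZ,AGJ}. The use of local groupoids in the non-integrable case is suggested in \cite[Remark 1.2]{BG}.

\subsection{Generalized K\"ahler structures on projective space}

One might hope that the equations \eqref{eq:gk} force integrability, at least locally or on compact manifolds. This is false, so neither the stacks nor the germs in Theorem~\ref{thm:A} can be replaced by Lie groupoids.

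\begin{mainthm}\label{thm:C}
There are a generalized K\"ahler structure on $\C P^3$ and a point $p$ such that $\pi_A$ is not integrable on any open neighbourhood of $p$. Hence no such neighbourhood has an integration by double Lie groupoids as in \cite[Theorem 3.20]{AGJ}.
\end{mainthm}

\subsection{Outline of the paper}

Section~\ref{sec:dirac} recalls the Manin triples of a generalized K\"ahler manifold and explains how to recover the metric from two complex $2$-forms. Section~\ref{sec:squares} introduces holomorphic squares and shows that their Lagrangian bisections give metrics. In Section~\ref{sec:integration} we construct the squares and prove Theorem~\ref{thm:A}. In Section~\ref{sec:potential} we classify them locally and deduce Theorem~\ref{thm:B}. Section~\ref{sec:example} contains the proof of Theorem~\ref{thm:C}.

\section{Holomorphic Dirac structures in generalized K\"ahler geometry}\label{sec:dirac}

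We follow the sign conventions of \cite[\S1]{AGJ}. Given a closed complex $3$-form $\cH$ on $M$, the bundle $\DT_\C M=T_\C M\oplus T^*_\C M$ has the pairing $\xi(v)+\eta(u)$ and the bracket
\begin{equation}\label{eq:bracket}
[u+\xi,v+\eta]=[u,v]+\Lie_u\eta-\iota_vd\xi+\iota_u\iota_v\cH .
\end{equation}
We denote its projections to $T_\C M$ and $T_\C^*M$ by $\rho$ and $\mu$. A Dirac structure is an involutive maximal isotropic subbundle $L$. The gauge transformation $e^\kappa(u+\xi)=u+\xi+\iota_u\kappa$ by a $2$-form $\kappa$ takes Dirac structures for $\cH$ to Dirac structures for $\cH+d\kappa$. The pullback of $L$ by a map $f$ is $f^!L=\{v+f^*\xi: df(v)+\xi\in L\}$, which is maximal isotropic at each point.

\subsection{The Manin triples}

\begin{definition}
A \emph{holomorphic Dirac manifold} $(X,\cH,\A)$ consists of a complex manifold $X$, a closed form $\cH$ of type $(3,0)+(2,1)$, and a subbundle $\A$ of $\DT_{1,0}X=T_{1,0}X\oplus T^*_{1,0}X$ such that $L_\A=\A\oplus T_{0,1}X$ is a Dirac structure for $\cH$. A \emph{Manin triple} $(X,\cH,\A,\B)$ consists of two such subbundles with $\A\oplus\B=\DT_{1,0}X$.
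\end{definition}

This is the Dolbeault description of Dirac structures in an exact holomorphic Courant algebroid. By the Dolbeault and Poincar\'e lemmas, $\cH$ is locally the differential of a $(2,0)$-form, so a local gauge transformation makes it zero. Then $\A$ is a Dirac structure in the ordinary holomorphic sense. An example is the graph $\Gr\sigma=\{\iota_\xi\sigma+\xi\}$ of a holomorphic Poisson structure. The real Lie algebroid underlying $\A$ is
\begin{equation}\label{eq:E}
E_\A=\{e\in L_\A:\rho(e)\text{ is real}\}=\{u+\bar u+\xi: u+\xi\in\A\}.
\end{equation}

We write $T^\pm_{0,1}$ for $T_{0,1}X_\pm$. On a generalized K\"ahler manifold, put
\begin{equation}\label{eq:normal}
\cH_\pm=\mp2i\del_\pm\omega_\pm=H\mp i\,d\omega_\pm,\qquad \beta_Z=-i(\omega_++\omega_-),\qquad \beta_W=-i(\omega_+-\omega_-).
\end{equation}

\begin{proposition}[{\cite{Gua}, \cite[Theorems 1.6 and 1.7, Corollary 1.11]{AGJ}}]\label{prop:triples}
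A generalized K\"ahler structure determines Manin triples $(X_\pm,\cH_\pm,\A_\pm,\B_\pm)$ by
\begin{equation}\label{eq:triples}
L_{\A_+}=T^+_{0,1}\oplus e^{\beta_Z}T^-_{0,1}=e^{\beta_Z}L_{\A_-},\qquad
L_{\B_+}=T^+_{0,1}\oplus e^{\beta_W}T^-_{1,0}=e^{\beta_W}\ol{L_{\B_-}}.
\end{equation}
The bundles $e^{i\omega_+}L_{\A_+}$ and $e^{i\omega_+}L_{\B_+}$ are eigenbundles of the two associated generalized complex structures $\J_A$ and $\J_B$. The Lie algebroids $E_{\A_+}$ and $E_{\B_+}$ are isomorphic to the cotangent algebroids of $\pi_A$ and $\pi_B$.
\end{proposition}

\subsection{Recovering the metric}

The following converse is a variant of \cite[Theorem 1.13]{AGJ}. It needs no Dirac structures, and the $2$-forms need not be imaginary.

\begin{proposition}\label{prop:metric}
Let $I_\pm$ be complex structures on $M$, let $\cH_\pm$ be closed forms of type $(3,0)+(2,1)$ for $I_\pm$, and let $\beta_Z,\beta_W$ be complex $2$-forms with the same real part, such that
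\begin{gather}
d\beta_Z=\cH_+-\cH_-,\qquad d\beta_W=\cH_+-\ol\cH_-,\label{eq:dbeta}\\
\beta_Z(T^+_{0,1},T^-_{0,1})=0,\qquad \beta_W(T^+_{0,1},T^-_{1,0})=0.\label{eq:orth}
\end{gather}
Let $\omega_\pm$ be the $(1,1)$-part, for $I_\pm$, of $F_\pm=-\frac12\Im(\beta_Z\pm\beta_W)$. Then the symmetric tensors $\omega_+(\cdot,I_+\cdot)$ and $\omega_-(\cdot,I_-\cdot)$ are equal to a single tensor $g$, and \eqref{eq:gk} holds.

The hypotheses and the forms $\omega_\pm$ are unchanged by the substitution
\begin{equation}\label{eq:subst}
\cH_\pm\mapsto\cH_\pm+d\kappa_\pm,\qquad \beta_Z\mapsto\beta_Z+\kappa_+-\kappa_-,\qquad \beta_W\mapsto\beta_W+\kappa_+-\bar\kappa_-,
\end{equation}
where $\kappa_\pm\in\Omega^{2,0}(X_\pm)$. There is exactly one such substitution after which \eqref{eq:normal} holds.
\end{proposition}

\begin{proof}
The substitution preserves the hypotheses by type, and it replaces $F_\pm$ by $F_\pm\mp\Im\kappa_\pm$. So it preserves $\omega_\pm$, and exactly one choice of $\kappa_\pm$ gives $F_\pm=\omega_\pm$. After making this choice, we have
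\[
\beta_Z=r-i(\omega_++\omega_-),\qquad \beta_W=r-i(\omega_+-\omega_-)
\]
for a real $2$-form $r$. Let $u\in T^+_{0,1}$, so that $-iu=I_+u$. The two conditions \eqref{eq:orth} say that
\[
r(u,v)+\omega_+(I_+u,v)+\omega_-(u,I_-v)=0
\]
for $v\in T^-_{0,1}$ and for $v\in T^-_{1,0}$, respectively. The left side is a real tensor, so it vanishes for all $u$ and $v$. Thus $r=\omega_+(\cdot,I_+\cdot)-\omega_-(\cdot,I_-\cdot)$. One side is skew and the other is symmetric, so both vanish.

Now \eqref{eq:dbeta} gives $\Re\cH_+=\Re\cH_-$ and $\Im\cH_\pm=\mp d\omega_\pm$. A form of type $(3,0)+(2,1)$ is determined by its imaginary part, so $\cH_\pm=\mp2i\del_\pm\omega_\pm$. Its real part is $\pm d^c_\pm\omega_\pm$, where $d^c=i(\delbar-\del)$. This proves \eqref{eq:gk} and \eqref{eq:normal}.
\end{proof}

\section{Dual pairs and holomorphic squares}\label{sec:squares}

In this section we define the holomorphic objects, and show that their Lagrangian bisections supply the forms required by Proposition~\ref{prop:metric}.

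By a \emph{space} we mean an \'etale differentiable stack. Such a stack is presented by a manifold, the disjoint union of its charts, together with an \'etale groupoid of transition maps. Forms, complex structures and maps to manifolds are objects on the charts which are invariant under the transition maps, and a map from a manifold to a space lifts locally to a chart. All arguments in this section take place in charts, so the reader may think of manifolds throughout.

\subsection{Holomorphic dual pairs}

The following is a holomorphic, twisted form of the dual pairs of \cite{FM}.

\begin{definition}\label{def:dual}
A \emph{dual pair} between holomorphic Dirac manifolds $(X_\pm,\cH_\pm,\A_\pm)$ of dimension $n$ is a complex space $Z$ of dimension $2n$, with holomorphic submersions $p_\pm:Z\to X_\pm$ and a smooth $(2,0)$-form $\Omega$, such that
\begin{enumerate}[label=\textup{(D\arabic*)},leftmargin=4em]
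\item $d\Omega=p_+^*\cH_+-p_-^*\cH_-$;
\item $p_+^!L_{\A_+}=e^\Omega\, p_-^!L_{\A_-}$;
\item no nonzero real vector lies in $\ker\Omega\cap\ker dp_+\cap\ker dp_-$.
\end{enumerate}
\end{definition}

Condition (D3) is equivalent to the same condition on vectors of type $(1,0)$. In a local gauge with $\cH_\pm=0$, the form $\Omega$ is closed and hence holomorphic.

\begin{lemma}\label{lem:lifts}
The following hold at each point of a dual pair. In \textup{(i)} and \textup{(ii)}, all vectors and covectors have type $(1,0)$.
\begin{enumerate}
\item For each $e=u+\xi\in\A_+$ there is a unique $\hat e\in\ker dp_-$ with $dp_+\hat e=u$ and $\iota_{\hat e}\Omega=p_+^*\xi$. The map $e\mapsto\hat e$ is an isomorphism from $\A_+$ to $\ker dp_-$. The same holds with the signs $\pm$ exchanged and $\Omega$ replaced by $-\Omega$.
\item If $\iota_v\Omega=p_+^*\xi_+-p_-^*\xi_-$, then $dp_\pm v+\xi_\pm\in\A_\pm$.
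\item $T_{0,1}Z=\{v\in\ker\Omega: dp_+v\in T_{0,1}X_+,\ dp_-v\in T_{0,1}X_-\}$. In particular, a diffeomorphism between dual pairs which preserves $p_\pm$ and $\Omega$ is holomorphic.
\end{enumerate}
\end{lemma}

\begin{proof}
A vector $v\in\ker dp_-$ lies in $p_-^!L_{\A_-}$. By (D2), $\iota_v\Omega=p_+^*\xi$ for a unique $\xi$, and $dp_+v+\xi\in\A_+$. The resulting map $\ker dp_-\to\A_+$ is injective by (D3), and both sides have dimension $n$. This proves (i). For (ii), every $e=u+\xi\in\A_+$ satisfies
\[
\xi(dp_+v)+\xi_+(u)=\Omega(\hat e,v)+\Omega(v,\hat e)=0.
\]
Since $\A_+$ is maximal isotropic, it contains $dp_+v+\xi_+$, and likewise for $\A_-$. Finally, the right side of (iii) contains $T_{0,1}Z$, and it meets $T_{1,0}Z$ trivially by (D3).
\end{proof}

A \emph{bisection} of $Z$ is a smooth map $\lambda:M\to Z$ from a manifold such that $p_\pm\circ\lambda$ are diffeomorphisms. We use these to write $X_\pm=(M,I_\pm)$. Pulling back (D1) and (D2), we see that $\beta=\lambda^*\Omega$ satisfies
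\begin{equation}\label{eq:gaugeeq}
d\beta=\cH_+-\cH_-,\qquad L_{\A_+}=e^\beta L_{\A_-}.
\end{equation}

\subsection{Holomorphic squares and their real locus}

\begin{definition}\label{def:square}
A \emph{holomorphic square} consists of Manin triples $(X_\pm,\cH_\pm,\A_\pm,\B_\pm)$, a dual pair $(Z,p_\pm,\Omega_Z)$ between $(X_+,\cH_+,\A_+)$ and $(X_-,\cH_-,\A_-)$, and a dual pair $(W,q_\pm,\Omega_W)$ between $(X_+,\cH_+,\B_+)$ and $(\ol X_-,\ol\cH_-,\ol\B_-)$.
\end{definition}

A pair of forms $\kappa_\pm\in\Omega^{2,0}(X_\pm)$ acts on squares: it acts by $e^{\kappa_\pm}$ on the Manin triples, adds $p_+^*\kappa_+-p_-^*\kappa_-$ to $\Omega_Z$, and adds $q_+^*\kappa_+-q_-^*\bar\kappa_-$ to $\Omega_W$. An \emph{isomorphism} of squares is such a gauge transformation, followed by biholomorphisms of $X_\pm,Z,W$ which preserve all the data.

As in \cite[Remark 3.19]{AGJ}, we form the fibre product $\cC\subset Z\times W\times\ol Z\times\ol W$ of quadruples $(z,w,z',w')$ with
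\begin{equation}\label{eq:corners}
p_+(z)=q_+(w),\qquad q_-(w)=p_-(z'),\qquad p_+(z')=q_+(w'),\qquad q_-(w')=p_-(z).
\end{equation}
These are holomorphic equations in $X_+,\ol X_-,\ol X_+,X_-$, which we call the four corners. Put
\[
\Omega_\cC=\Omega_Z-\Omega_W+\ol\Omega_Z-\ol\Omega_W,\qquad \tau(z,w,z',w')=(z',w',z,w),
\]
where each form is pulled back from the corresponding factor. The fixed locus of $\tau$, taken in charts, is $\cS=Z\times_{X_+\times X_-}W$.

\begin{proposition}\label{prop:C}
The space $(\cC,\Omega_\cC)$ is holomorphic symplectic of dimension $4n$, and $\tau$ is an anti-holomorphic involution with $\tau^*\Omega_\cC=\ol\Omega_\cC$. The form $\Omega_\cC$ restricts to the real symplectic form $\omega_\cS=2\Re(\Omega_Z-\Omega_W)$ on $\cS$, and $\dim_\R\cS=4n$.
\end{proposition}

\begin{proof}
At each corner, a dual pair for $\A$ meets a dual pair for $\B$. By Lemma~\ref{lem:lifts}(i), the two sides of the equation at that corner can be varied in the directions $\rho(\A)$ and $\rho(\B)$ without affecting the other corners. Since $\rho(\A)+\rho(\B)=T_{1,0}$, the equations \eqref{eq:corners} are transverse, and $\cC$ is smooth of dimension $8n-4n$. By (D1), the terms of $d\Omega_\cC$ cancel in pairs. So $\Omega_\cC$ is a closed $(2,0)$-form, and it is holomorphic.

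Let $v=(v_1,\dots,v_4)\in T_{1,0}\cC$ lie in its kernel. The contraction of $v$ with the form on the ambient product is then conormal to $\cC$. Thus there is a covector at each corner, say $\xi_1,\dots,\xi_4$ in the order \eqref{eq:corners}, with
\begin{align*}
\iota_{v_1}\Omega_Z&=p_+^*\xi_1-p_-^*\xi_4,& \iota_{v_2}\Omega_W&=q_+^*\xi_1-q_-^*\xi_2,\\
\iota_{v_3}\ol\Omega_Z&=p_+^*\xi_3-p_-^*\xi_2,& \iota_{v_4}\ol\Omega_W&=q_+^*\xi_3-q_-^*\xi_4 .
\end{align*}
Let $u_j$ be the image of $v$ at the $j$th corner. By Lemma~\ref{lem:lifts}(ii), $u_j+\xi_j$ lies in both Dirac structures of that corner, so it is zero. Then $v=0$ by (D3).

The assertions about $\tau$ are clear from its formula. It preserves the real symplectic form $\Re\Omega_\cC$, so its fixed locus is symplectic. This locus has half the real dimension of $\cC$ because $\tau$ is anti-holomorphic.
\end{proof}

\subsection{From Lagrangian bisections to metrics}

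A \emph{Lagrangian bisection} is a map $\lambda=(\lambda_Z,\lambda_W):M\to\cS$, taken up to reparametrization, whose components are bisections and which satisfies $\lambda^*\omega_\cS=0$. Both components give the same identifications $X_\pm=(M,I_\pm)$.

\begin{theorem}\label{thm:reconstruction}
For a Lagrangian bisection of any holomorphic square, the forms $\beta_Z=\lambda_Z^*\Omega_Z$ and $\beta_W=\lambda_W^*\Omega_W$ satisfy the hypotheses of Proposition~\ref{prop:metric}. The resulting solution $(g,I_+,I_-)$ of \eqref{eq:gk} is invariant under isomorphisms of squares with bisection.
\end{theorem}

\begin{proof}
The Lagrangian condition says that $\Re\beta_Z=\Re\beta_W$, and \eqref{eq:dbeta} follows from \eqref{eq:gaugeeq}. Also by \eqref{eq:gaugeeq},
\begin{equation}\label{eq:contain}
T^+_{0,1}+e^{\beta_Z}T^-_{0,1}\subset L_{\A_+},\qquad T^+_{0,1}+e^{\beta_W}T^-_{1,0}\subset L_{\B_+}.
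\end{equation}
The right sides are isotropic, which gives \eqref{eq:orth}. A gauge transformation of the square acts by the substitution \eqref{eq:subst}, so it does not change $g$.
\end{proof}

We call $\lambda$ \emph{positive} if $g$ is positive definite. In that case $(g,I_+,I_-)$ is generalized K\"ahler.

\section{Integration of arbitrary generalized K\"ahler structures}\label{sec:integration}

We now show that every gauge equivalence \eqref{eq:gaugeeq} comes from a dual pair with a bisection, both as a germ of manifold and as a complete stack, and that these are unique. Both are obtained from one computation on the space of Lie algebroid paths.

\subsection{The $2$-form on paths}

Let $(X,\cH,\A)$ be a holomorphic Dirac manifold of dimension $n$, and write $L=L_\A$ and $E=E_\A$. An \emph{$E$-path} is a path $a:[0,1]\to E$ whose base path $\gamma$ satisfies $\dot\gamma=\rho(a)$. Consider a smooth family of $E$-paths parametrized by a manifold $N$. It has endpoint maps $\sss=\gamma_0$ and $\ttt=\gamma_1$ from $N$ to $X$, and it defines a complex $2$-form on $N$:
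\begin{equation}\label{eq:Theta}
\Theta=\int_0^1\Big(d\big(\gamma_\eps^*\,\mu(a_\eps)\big)+\gamma_\eps^*\,\iota_{\dot\gamma_\eps}\cH\Big)\,d\eps .
\end{equation}
For real Dirac structures, this is the form used in \cite{BCWZ}.

Let $e_1,\dots,e_{2n}$ be a local frame of $E$, and write $a=a^ie_i$ and $[e_i,e_j]=c_{ij}^he_h$. Given $v\in TN$, let $\delta$ denote the derivative along $v$, and consider the linear equation
\begin{equation}\label{eq:ode}
\dot b^h=\delta a^h-c_{ij}^ha^ib^j
\end{equation}
for a section $b=b^je_j$ along $\gamma$. We solve it successively on subintervals over which frames are available. Following \cite{CF}, we call $v$ an \emph{infinitesimal homotopy} if $d\sss(v)=0$ and the solution with $b(0)=0$ has $b(1)=0$.

\begin{lemma}\label{lem:paths}
For every family of $E$-paths,
\begin{equation}\label{eq:pathrel}
d\Theta=\ttt^*\cH-\sss^*\cH,\qquad \ttt^!L=e^\Theta\,\sss^!L .
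\end{equation}
Infinitesimal homotopies lie in $\ker\Theta\cap\ker d\sss\cap\ker d\ttt$. If $\ttt$ is a submersion, they are the only real vectors in this intersection.
\end{lemma}

\begin{proof}
Since $\cH$ is closed, the differential of the integrand in \eqref{eq:Theta} is $\frac{d}{d\eps}\gamma_\eps^*\cH$. This gives the first identity.

Add a frame of $T_{0,1}X$ to the frame of $E$, to obtain sections $e_j=u_j+\xi_j$, $j\le 3n$, which span $L$ over $\C$. Choose functions $c^h_{ij}$ with $[e_i,e_j]=c_{ij}^he_h$ for $i\le 2n$ and all $j$, keeping the previous ones when $j\le 2n$. Let $v\in T_\C N$, and let $b(0)\in L$ satisfy $\rho(b(0))=d\sss(v)$. Let $b$ be the solution of \eqref{eq:ode}, where now $j,h\le 3n$. We claim that
\begin{equation}\label{eq:claim}
\rho(b(1))=d\ttt(v),\qquad \iota_v\Theta=\ttt^*\mu(b(1))-\sss^*\mu(b(0)).
\end{equation}
In local coordinates, $\dot\gamma=a^iu_i$ and \eqref{eq:ode} give
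\[
\tfrac{d}{d\eps}(\delta\gamma-b^ju_j)=a^i\,Du_i\,(\delta\gamma-b^ju_j),
\]
where $Du_i$ is the Jacobian matrix of $u_i$. Hence $\delta\gamma=b^ju_j$ for all $\eps$, which is the first part of \eqref{eq:claim}. Let $\delta'$ be the derivative along a second vector $v'$, and put $y=\delta'\gamma$. The integrand of $\Theta(v,v')$ is
\[
\delta a^i\,\xi_i(y)-\delta'a^i\,b^j\xi_i(u_j)+a^ib^j\big(\iota_{u_j}d\xi_i-\iota_{u_i}\iota_{u_j}\cH\big)(y).
\]
On the other hand,
\[
\tfrac{d}{d\eps}\big(b^j\xi_j(y)\big)=\dot b^j\xi_j(y)+\delta'a^i\,b^j\xi_j(u_i)+a^ib^j(\Lie_{u_i}\xi_j)(y).
\]
The middle terms agree because $L$ is isotropic. By \eqref{eq:bracket}, the difference of the two expressions is therefore $(\delta a^h-\dot b^h-c^h_{ij}a^ib^j)\xi_h(y)$, which is zero. Integration over $[0,1]$ proves \eqref{eq:claim}.

The claim says that $e^\Theta\sss^!L\subset\ttt^!L$, and the two sides have the same dimension. If $v$ is real and $d\sss(v)=0$, we may take $b(0)=0$. Then $b$ is the solution in $E$ considered before the lemma, and the last two assertions follow from \eqref{eq:claim}.
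\end{proof}

The paths are real objects. The complex structure on the dual pair is supplied by the next lemma.

\begin{lemma}\label{lem:complex}
Let $(X_\pm,\cH_\pm,\A_\pm)$ be holomorphic Dirac manifolds of dimension $n$. Let $Z$ be a real space of dimension $4n$, with submersions $p_\pm:Z\to X_\pm$ and a complex $2$-form $\Omega$ satisfying \textup{(D1)--(D3)}. Then there is a unique complex structure on $Z$ which makes it a dual pair.
\end{lemma}

\begin{proof}
Let $V_\pm=dp_\pm^{-1}(T_{0,1}X_\pm)$. These are involutive subbundles of $T_\C Z$ of rank $3n$. By Lemma~\ref{lem:lifts}(iii), the only candidate for $T_{0,1}Z$ is $D=V_+\cap V_-\cap\ker\Omega$.

By (D2), $V_+$ and $e^\Omega V_-$ lie in the same isotropic bundle, so $\Omega(V_+,V_-)=0$. Suppose that $V_++V_-$ has codimension $c$ at a point. Then $V_+\cap V_-$ has dimension $2n+c$, and $\Omega$ maps it to the annihilator of $V_++V_-$, which has dimension $c$. Hence $\dim D\ge2n$. A real vector in $D$ is killed by $dp_\pm$, so it vanishes by (D3). Therefore $D\cap\ol D=0$, and $D$ is a smooth bundle of rank $2n$.

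If $u,v$ are sections of $D$, then $\iota_{[u,v]}\Omega=-\iota_v\iota_ud\Omega$. This vanishes by (D1), because $\cH_\pm$ has type $(3,0)+(2,1)$. So $D$ is involutive, and it defines a complex structure by the Newlander--Nirenberg theorem. By construction $p_\pm$ are holomorphic and $\Omega$ has type $(2,0)$.
\end{proof}

\subsection{Integration by germs of manifolds}

In this subsection and the next, we fix holomorphic Dirac manifolds $(X_\pm,\cH_\pm,\A_\pm)$ with the same underlying manifold $M$, and a form $\beta$ satisfying \eqref{eq:gaugeeq}. We say that a dual pair with a bisection $\lambda$ \emph{integrates} $\beta$ if $p_\pm\circ\lambda=\id$ and $\lambda^*\Omega=\beta$. We take $E=E_{\A_+}$. On any family of $E$-paths, Lemma~\ref{lem:paths} shows that
\begin{equation}\label{eq:shuffle}
p_+=\ttt,\qquad p_-=\sss,\qquad \Omega=\Theta+\sss^*\beta
\end{equation}
satisfy (D1) and (D2).

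\begin{proposition}\label{prop:local}
There is a dual pair integrating $\beta$ which is a Hausdorff manifold. Between any two such dual pairs there is a unique germ of biholomorphism along the bisections which preserves $p_\pm$, $\Omega$ and $\lambda$.
\end{proposition}

\begin{proof}
For existence we follow \cite{FM}. Choose a linear connection on $E$. For $e\in E$, let $a_e$ be the $E$-path which starts at $e$ and is parallel along its base path. It is defined on $[0,1]$ for $e$ in a neighbourhood $U$ of the zero section. We give $U$ the structure \eqref{eq:shuffle}. On the zero section, $\sss=\ttt=\id$ and $\Theta$ pulls back to zero.

At a point $0_x$, the kernel of $d\sss$ is $E_x$. For $v=e\in E_x$ we have $a=0$ and $\delta a=e$, so the solution of \eqref{eq:ode} is $b(\eps)=\eps e$. Thus there is no nonzero infinitesimal homotopy at $0_x$, and (D3) holds there by Lemma~\ref{lem:paths}. After shrinking $U$, the maps $\sss,\ttt$ are submersions and (D3) holds everywhere. By Lemma~\ref{lem:complex}, $U$ is a dual pair, and with its zero section it integrates $\beta$.

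Now let $(Z,p_\pm,\Omega,\lambda)$ be any Hausdorff manifold integrating $\beta$. Adding to the lifts of Lemma~\ref{lem:lifts}(i) their conjugates, we obtain an isomorphism $e\mapsto e^\sharp$ from $p_+^*E$ to the real kernel of $dp_-$, characterized by
\[
dp_+e^\sharp=\rho(e),\qquad \iota_{e^\sharp}\Omega=p_+^*\mu(e).
\]
For $e$ near the zero section, define a lift $\psi_\eps(e)\in Z$ of the base path of $a_e$ by
\[
\tfrac{d}{d\eps}\psi_\eps(e)=a_e(\eps)^\sharp,\qquad \psi_0(e)=\lambda(\sss(e)).
\]
Then $p_+\psi_1=\ttt$ and $p_-\psi_1=\sss$. By Cartan's formula and (D1), $\frac{d}{d\eps}\psi_\eps^*\Omega$ is the integrand of \eqref{eq:Theta}. Hence $\psi_1^*\Omega=\Theta+\sss^*\beta$.

The map $\psi_1$ equals $\lambda$ on the zero section. Since $\psi_1(\eps e)=\psi_\eps(e)$, its vertical derivative there is $e\mapsto e^\sharp$, whose image is complementary to $d\lambda(TM)$. So $\psi_1$ is a diffeomorphism between neighbourhoods of the bisections, and it is holomorphic by Lemma~\ref{lem:lifts}(iii). Finally, an isomorphism preserving $p_\pm,\Omega,\lambda$ preserves the lifts $e^\sharp$. It therefore intertwines the maps $\psi_1$, and this determines it.
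\end{proof}

\subsection{Integration by \'etale stacks}

We use the following results of Crainic and Fernandes \cite[\S4]{CF} and of Tseng and Zhu \cite[Theorems 1.2 and 1.3, \S2]{TZ}. The $C^1$ $E$-paths which vanish to first order at both ends form a Banach manifold. The infinitesimal homotopies are the tangent vectors to a foliation of it, whose codimension is the dimension of the total space of $E$, here $4n$. The holonomy groupoid of this foliation presents an \'etale stack $\cG$, whose charts are transversals. It is a groupoid over $M$, with the axioms holding up to $2$-isomorphism. Its source and target are the submersions $\sss$ and $\ttt$, its units are the zero paths, and its multiplication $\mm$ is induced by concatenation. The stack $\cG$ is a manifold, possibly non-Hausdorff, if and only if $E$ is integrable, and it is then the source-simply-connected integration of $E$.

By Lemma~\ref{lem:paths}, vectors tangent to the foliation are in the kernels of $\Theta$ and $d\Theta$. So $\Theta$ is basic and defines a $2$-form on $\cG$. The integral \eqref{eq:Theta} is invariant under reparametrization and additive under concatenation, so $\mm^*\Theta=\pr_1^*\Theta+\pr_2^*\Theta$. Note that $(\cG,\Theta)$ depends only on $(X_+,\cH_+,\A_+)$.

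\begin{definition}\label{def:complete}
A dual pair $Z$ is \emph{complete} if it is a principal $\cG$-bundle over $X_-$, compatibly with the forms. That is, there is an action $\mm:\cG\times_{\sss,p_+}Z\to Z$ with $p_+\mm=\ttt\,\pr_1$ and $p_-\mm=p_-\pr_2$, such that
\[
\mm^*\Omega=\pr_1^*\Theta+\pr_2^*\Omega
\]
and $(\mm,\pr_2):\cG\times_{\sss,p_+}Z\to Z\times_{X_-}Z$ is an isomorphism. A holomorphic square is \emph{complete} if $Z$ and $W$ are complete.
\end{definition}

A gauge transformation by $\kappa_+$ identifies the Lie algebroids $E$, and it adds $\frac{d}{d\eps}\gamma_\eps^*\kappa_+$ to the integrand of \eqref{eq:Theta}. It therefore adds $\ttt^*\kappa_+-\sss^*\kappa_+$ to $\Theta$, and so completeness is preserved by isomorphisms of squares.

\begin{proposition}\label{prop:global}
The stack $\cG$, with the structure \eqref{eq:shuffle} and the unit bisection, is a complete dual pair integrating $\beta$. Every complete dual pair integrating $\beta$ is isomorphic to it.
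\end{proposition}

\begin{proof}
A transversal to the foliation contains no nonzero infinitesimal homotopy, so (D3) holds by Lemma~\ref{lem:paths}. Lemma~\ref{lem:complex} makes $\cG$ a dual pair, and the unit pulls $\Omega$ back to $\beta$. Left multiplication satisfies $\mm^*\Omega=\pr_1^*\Theta+\pr_2^*\Omega$, because $\Theta$ is multiplicative and $\sss\mm=\sss\,\pr_2$. The map $(h,h')\mapsto(hh',h')$ has the inverse $(h,h')\mapsto(hh'^{-1},h')$. So $\cG$ is complete.

Let $(Z,\lambda)$ be any complete dual pair integrating $\beta$. Pull back the isomorphism $(\mm,\pr_2)$ along $\lambda$ in the second factor. The result is an isomorphism $\cG\to Z$, given by $h\mapsto h\cdot\lambda(\sss(h))$. It takes the unit to $\lambda$, it takes $\ttt,\sss$ to $p_+,p_-$, and it pulls $\Omega$ back to $\Theta+\sss^*\beta$. It is holomorphic by Lemma~\ref{lem:lifts}(iii).
\end{proof}

\subsection{The correspondence}

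\begin{proof}[Proof of Theorem~\ref{thm:A}]
The assertions about $\cC$, $\cS$ and the construction of the metric are Proposition~\ref{prop:C} and Theorem~\ref{thm:reconstruction}.

Given a generalized K\"ahler manifold, take the Manin triples of Proposition~\ref{prop:triples}. By \eqref{eq:normal} and \eqref{eq:triples}, the form $\beta_Z$ satisfies \eqref{eq:gaugeeq} for $\A_+$ and $\A_-$, and $\beta_W$ satisfies it for $\B_+$ and $\ol\B_-$. Integrate both forms, either by Proposition~\ref{prop:local} or by Proposition~\ref{prop:global}. This gives a square of Hausdorff manifolds or a complete square, with a bisection $\lambda$. Since $\beta_Z$ and $\beta_W$ are imaginary, $\lambda$ is Lagrangian. Since $F_\pm=\omega_\pm$, it induces the given structure.

Conversely, consider any square with a positive Lagrangian bisection which induces this structure. By Proposition~\ref{prop:metric}, there is exactly one gauge transformation after which $\cH_\pm,\beta_Z,\beta_W$ are given by \eqref{eq:normal}. The left sides of \eqref{eq:contain} then have rank $2n$ by Proposition~\ref{prop:triples}, so the inclusions are equalities. Together with \eqref{eq:gaugeeq}, this shows that the Manin triples of the square are those in \eqref{eq:triples}. Thus $Z$ and $W$ integrate the forms $\beta_Z$ and $\beta_W$ of the previous paragraph.

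If the square is complete, Proposition~\ref{prop:global} identifies it with the one constructed above. Its stacks $Z$ and $W$ are then those of the algebroids $E_{\A_+}$ and $E_{\B_+}$, which are the cotangent algebroids of $\pi_A$ and $\pi_B$. This proves (i).

For (ii), consider two germs inducing the same structure on $M$. Proposition~\ref{prop:local} gives an isomorphism between them over the identity of $M$. Any such isomorphism has its gauge part determined by the uniqueness in Proposition~\ref{prop:metric}, and its remaining part determined by the uniqueness in Proposition~\ref{prop:local}. So the functor is fully faithful, and we have seen that it is essentially surjective.
\end{proof}

\begin{definition}
The \emph{generalized K\"ahler class} of a generalized K\"ahler manifold is the isomorphism class of its complete square.
\end{definition}

By Theorem~\ref{thm:A}(i), the structures in a class are exactly those given by the positive Lagrangian bisections of one complete square.

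\begin{remark}
For a K\"ahler manifold, $E_{\A_+}=T^*_{1,0}X$ has zero anchor and bracket. So $Z$ is the cotangent bundle with its canonical form twisted by $-2i\omega$, which is Donaldson's space \cite{Don}. If $\pi_A$ and $\pi_B$ are integrable, the manifolds underlying $Z$ and $W$ are their source-simply-connected groupoids, and $\cC$ is the Lu--Weinstein fibre product used in \cite[\S3]{AGJ}.
\end{remark}

\section{Local normal forms and the potential}\label{sec:potential}

By Theorem~\ref{thm:A}(ii), the local study of generalized K\"ahler structures has two parts: the classification of germs of squares, and the description of their Lagrangian bisections. We carry these out in turn. All objects in this section are germs, and all $3$-forms $\cH$ are zero unless stated otherwise.

\subsection{The standard squares}

Let $\sigma$ be a holomorphic Poisson structure on $P=(\C^l,0)$. Apply the construction of Proposition~\ref{prop:local} with $\A_\pm=\Gr\sigma$, $\beta=0$, and the flat connection given by the coordinates. The parallel paths have constant covector part $-\zeta_jdz^j$, and their base paths solve the differential equation in \eqref{eq:karasev}. The mean $z$ of the base path equals $\gamma(0)$ when $\zeta=0$, so $(z,\zeta)$ are coordinates. Formula \eqref{eq:Theta} gives $\Theta=dz^j\wedge d\zeta_j$. We obtain a dual pair
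\[
\Sigma(\sigma)=\big(\C^{2l},\ \ttt_\sigma,\ \sss_\sigma,\ dz\wedge d\zeta\big).
\]
Its complex structure is the standard one, by the uniqueness in Lemma~\ref{lem:complex}. If $\sigma(0)=0$, then $\ttt_\sigma(0,\zeta)=\sss_\sigma(0,\zeta)=0$, and hence
\begin{equation}\label{eq:firstorder}
d\ttt_\sigma=d\sss_\sigma=dz\quad\text{at the origin}.
\end{equation}

Now let $(P,\sigma_A)$ and $(Q,\sigma_B)$ be holomorphic Poisson germs which vanish at their base points, and let $(R,\varpi)$ be a complex symplectic vector space. The \emph{standard triple} on $P\times Q\times R$ is
\begin{equation}\label{eq:standard}
\A=e^{\varpi}\,\pr_P^!\Gr\sigma_A,\qquad \B=\pr_Q^!\Gr\sigma_B.
\end{equation}
It is the product of the Manin triples $(\Gr\sigma_A,TP)$, $(TQ,\Gr\sigma_B)$ and $(e^\varpi TR,TR)$.

\begin{definition}
Let $(R_\pm,\varpi_\pm)$ be complex symplectic vector spaces of dimension $2k$. The \emph{standard square} of $(\sigma_A,\sigma_B,k)$ has the standard triples on $X_+=P\times Q\times R_+$ and $X_-=P\times\ol Q\times R_-$, where $\ol Q$ carries $\bar\sigma_B$, and the dual pairs
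\begin{align*}
Z&=\Sigma(\sigma_A)\times(Q\times R_+)\times(\ol Q\times R_-),& \Omega_Z&=dz\wedge d\zeta+\varpi_+-\varpi_-,\\
W&=\Sigma(\sigma_B)\times(P\times R_+)\times(\ol P\times\ol R_-),& \Omega_W&=dw\wedge d\eta .
\end{align*}
Here $(w,\eta)$ are the coordinates on $\Sigma(\sigma_B)$. The maps $p_+$ and $q_+$ are given by $\ttt$ and the second factor, and $p_-$ and $q_-$ by $\sss$ and the third factor.
\end{definition}

For the standard square, the fibre product $\cS$ is
\begin{equation}\label{eq:Sstandard}
\cS=\Sigma(\sigma_A)\times\Sigma(\sigma_B)\times R_+\times R_-,\qquad
\Omega_Z-\Omega_W=dz\wedge d\zeta-dw\wedge d\eta+\varpi_+-\varpi_-.
\end{equation}
Its projections to $X_+$ and $X_-$ are $(\ttt_{\sigma_A},\ttt_{\sigma_B},\pr_{R_+})$ and $(\sss_{\sigma_A},\sss_{\sigma_B},\pr_{R_-})$.

\subsection{Local classification of holomorphic squares}

We first treat the corners of the square, and then its edges.

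\begin{lemma}\label{lem:split}
Every germ of Manin triple becomes standard after a gauge transformation by a $(2,0)$-form and a biholomorphism.
\end{lemma}

\begin{proof}
We may assume that $\cH=0$, and work with holomorphic objects only.

\textbf{Step 1.} We split each Dirac structure separately. This is the holomorphic form of Blohmann's theorem \cite{Blo}. Suppose that $\A$ has a section $u+\xi$ with $u\neq0$ at the base point. Choose coordinates with $u=\del/\del x_1$, and put $\theta=\int_0^{x_1}\xi\,dx_1$, integrating the coefficients of $\xi$. By isotropy $\xi(u)=0$, so $\iota_ud\theta=\xi$, and $e^{-d\theta}\A$ contains $u$. This Dirac structure is then orthogonal to $u$ and invariant under its flow. So it is the pullback of a Dirac structure on $\{x_1=0\}$.

We repeat this until $\rho$ vanishes at the base point. The Dirac structure which remains is the graph of a Poisson structure vanishing there. Treating $\B$ in the same way, and making a gauge transformation, we obtain
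\[
\A=e^\alpha f_P^!\Gr\sigma_A,\qquad \B=f_Q^!\Gr\sigma_B
\]
for submersions $f_P,f_Q$ to $P,Q$ and a closed $2$-form $\alpha$. At the base point, $\ker df_P=\rho(\A)$ and $\ker df_Q=\rho(\B)$ span the tangent space. So $(f_P,f_Q)$ is a submersion, and we may write $X=P\times Q\times R$ with $R$ a vector space.

\textbf{Step 2.} We normalize $\alpha$ by Moser's method. Put $\A'=\pr_P^!\Gr\sigma_A$. At the base point,
\[
\A'=TQ\oplus TR\oplus T^*P,\qquad \B=TP\oplus TR\oplus T^*Q.
\]
For any $2$-form $\alpha'$, the intersection $e^{\alpha'}\A'\cap\B$ at that point is therefore isomorphic to the kernel of $\alpha'|_{TR}$. So the value of $\alpha|_{TR}$ at the base point is a symplectic form $\varpi$ on $R$, which we pull back to $X$. Moreover, if $\alpha_\eps=\varpi+\eps(\alpha-\varpi)$, then $e^{\alpha_\eps}\A'$ is complementary to $\B$ near the base point for all $\eps\in[0,1]$.

Write $\alpha-\varpi=d\theta$, where $\theta$ vanishes at the base point. There is a unique section $u_\eps+\xi_\eps$ of $\B$ such that $u_\eps+\xi_\eps-\theta$ lies in $e^{\alpha_\eps}\A'$. It vanishes at the base point, so the flow $\phi_\eps$ of $u_\eps$ is defined near that point up to time $1$. Along this flow, the section defines a family of $E_\B$-paths with $\sss=\id$ and $\ttt=\phi_1$. By \eqref{eq:pathrel},
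\[
\phi_1^!\B=e^\kappa\B,\qquad \kappa=\int_0^1\phi_\eps^*d\xi_\eps\,d\eps .
\]
In the same way, the section $u_\eps+\xi_\eps-\theta-\iota_{u_\eps}\alpha_\eps$ of $\A'$ gives $\phi_1^!\A'=e^{\kappa'}\A'$, with
\[
\kappa'=\kappa-\int_0^1\phi_\eps^*(d\theta+\Lie_{u_\eps}\alpha_\eps)\,d\eps=\kappa-\phi_1^*\alpha+\varpi .
\]
Hence $\phi_1^!\A=e^{\kappa+\varpi}\A'$, and $e^{-\kappa}\phi_1^!$ takes the triple to \eqref{eq:standard}.
\end{proof}

\begin{lemma}\label{lem:edge}
Let $(P_\pm,\sigma_\pm)$ be holomorphic Poisson germs vanishing at their base points. Let $Z$ be a germ of dual pair between the Dirac structures $\pr_{P_\pm}^!\Gr\sigma_\pm$ on products $P_\pm\times N_\pm$. Then there is a Poisson isomorphism $P_+\cong P_-$ under which $Z$ is isomorphic to $\Sigma(\sigma_+)\times N_+\times N_-$, with the form pulled back from $\Sigma(\sigma_+)$.
\end{lemma}

\begin{proof}
The coordinate vector fields on $N_\pm$ are sections of the Dirac structures with zero covector part. By Lemma~\ref{lem:lifts}(i), they lift to holomorphic vector fields on $Z$ in $\ker\Omega$. Since $\Omega$ is closed, the brackets of the lifts lie in $\ker\Omega\cap\ker dp_+\cap\ker dp_-$, and so they vanish. The flows of the lifts identify $Z$ with $Z_0\times N_+\times N_-$, where $Z_0$ is the fibre of $Z\to N_+\times N_-$ through the base point. The form $\Omega$, and the components $\ttt,\sss$ of $p_+,p_-$ in $P_+,P_-$, are pulled back from $Z_0$. Thus $Z_0$ satisfies (D1)--(D3) for $\Gr\sigma_\pm$, and $\dim Z_0=\dim P_++\dim P_-$.

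Apply $\rho$ to (D2) at the base point of $Z_0$. Since $\sigma_\pm$ vanish there, we find that $\ker d\ttt=\ker d\sss$. Call this subspace $V$. It follows that $\dim P_+=\dim P_-$, so $Z_0$ is a dual pair. By Lemma~\ref{lem:lifts}(i), $\Omega$ maps $V$ isomorphically to its annihilator. Hence $\Omega$ is symplectic and $V$ is Lagrangian.

By the holomorphic Darboux theorem, there is a holomorphic Lagrangian submanifold through the base point which is transverse to $V$. It is a bisection with $\beta=0$. By \eqref{eq:gaugeeq}, the biholomorphism $P_+\cong P_-$ which it defines is Poisson. The uniqueness in Proposition~\ref{prop:local} now identifies $Z_0$ with $\Sigma(\sigma_+)$.
\end{proof}

\begin{theorem}\label{thm:classification}
Near any point of $\cS$, in charts, a holomorphic square is isomorphic to the standard square of a triple $(\sigma_A,\sigma_B,k)$. The integer $k$ and the isomorphism classes of $\sigma_A$ and $\sigma_B$ are unique.
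\end{theorem}

\begin{proof}
Use Lemma~\ref{lem:split} to write $X_\pm=P_\pm\times Q_\pm\times R_\pm$ with standard triples. Apply Lemma~\ref{lem:edge} to $Z$ with the form $\Omega_Z-p_+^*\varpi_++p_-^*\varpi_-$. This identifies $P_+$ with $P_-$ as Poisson germs and puts $Z$ in standard form. Apply it also to $(W,\Omega_W)$. This identifies $Q_+$ with $\ol Q_-$ and puts $W$ in standard form. The two identifications concern different factors of $X_-$, so they can be made simultaneously. Counting dimensions gives $\dim R_+=\dim R_-$.

The splittings of $X_+$ and $X_-$ in this argument were arbitrary and independent. Given two standard forms of the same square, take the splitting of $X_+$ from the first and that of $X_-$ from the second. The argument then gives isomorphisms between the corresponding Poisson germs, and $k$ is determined by $n=l+m+2k$.
\end{proof}

\subsection{The generalized K\"ahler potential}

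In the standard square, $\omega_\cS$ is twice the real part of the constant holomorphic form \eqref{eq:Sstandard}. It remains to write a bisection as a graph. Choose linear coordinates $(x_\pm,y_\pm)$ on $R_\pm$ with $\varpi_\pm=\pm dx_\pm\wedge dy_\pm$.

\begin{lemma}\label{lem:polar}
Given a Lagrangian bisection through the origin of a standard square, the coordinates $(x_\pm,y_\pm)$ can be chosen so that $(z,w,x_+,x_-)$ restrict to coordinates on the bisection.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the tangent space to the bisection at the origin, and let $\Lambda_0=\Lambda\cap\{z=w=0\}$. The projection $\Lambda\to TX_+$ is an isomorphism, so by \eqref{eq:firstorder} the projection $\Lambda_0\to R_+$ is an isomorphism. Hence $\Lambda_0$ embeds in $R=R_+\oplus R_-$ as a real Lagrangian subspace for $\Re(\varpi_+-\varpi_-)$. Let $Y$ be the product of the complex Lagrangian Grassmannians of $R_+$ and $R_-$, whose points we regard as subspaces of $R$. We need $N\in Y$ with $N\cap\Lambda_0=0$, since we can then choose coordinates with $N=\{x_+=x_-=0\}$.

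The complexification of $\Lambda_0$ is a complex Lagrangian subspace of $R\otimes_\R\C=R\oplus\ol R$. In any system of linear Darboux coordinates, every Lagrangian subspace is transverse to some coordinate Lagrangian subspace \cite[\S41]{Arn}. So $\Lambda_0\otimes\C$ is transverse to $N_1\oplus\ol N_2$ for some $N_1,N_2\in Y$. The pairs for which this fails therefore form a proper analytic subset of the connected complex manifold $Y\times\ol Y$. Such a subset cannot contain the diagonal, which is totally real of half the real dimension. A point of the diagonal outside it is the required $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Write $q=(z,w,x_+,x_-)$ and $p=(\zeta,-\eta,y_+,y_-)$, so that the form in \eqref{eq:Sstandard} is $dq\wedge dp$. A graph $p=p(q)$ through the origin is Lagrangian for $\omega_\cS$ if and only if $2\Re(p\,dq)$ is closed. This means that $p=K_q$ for a real function $K$ with $dK(0)=0$. The projections of this graph to $X_\pm$, in holomorphic coordinates, are the maps $\Phi_\pm$ of \eqref{eq:Phi}. So it is a bisection exactly when these are local diffeomorphisms. On the graph,
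\[
\beta_Z-\beta_W=dq\wedge dK_q=\del\delbar K,
\]
so $F_-=\frac i2\del\delbar K$, and the tensor $g$ of Theorem~\ref{thm:reconstruction} is \eqref{eq:metric}. Thus a positive $K$ defines a generalized K\"ahler structure.

By \eqref{eq:firstorder}, the values of $d\Phi_\pm$ and $g$ at the origin depend only on the Hessian of $K$. To find a positive function, take $c>0$ and
\[
K=|z|^2-|w|^2+2\Re(x_+\cdot x_-)+c\,(|x_+|^2+|x_-|^2).
\]
The linear parts of $\Phi_+$ and $\Phi_-$ are $(z,w,x_+,x_-+c\bar x_+)$ and $(z,\bar w,x_-,x_++c\bar x_-)$, which are invertible. At the origin, $F$ and $I_-$ split along $\C^l\oplus\C^m\oplus\C^{2k}$, and $g$ is Euclidean on the first two summands. On the third, $F$ is $c$ times the standard K\"ahler form, and $I_-$ tends to the standard complex structure as $c\to0$. So $g$ is positive definite for small $c$. This proves (i).

Any generalized K\"ahler manifold comes from a square with a positive Lagrangian bisection, by Theorem~\ref{thm:A}(ii). Near any point of the bisection, the square is standard by Theorem~\ref{thm:classification}, and the bisection is a graph over $q$ by Lemma~\ref{lem:polar}. This proves (ii).

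By Theorem~\ref{thm:A}(ii), isomorphic generalized K\"ahler germs have isomorphic germs of squares. So the first part of (iii) follows from Theorem~\ref{thm:classification}. Finally, $l$ is the codimension of $\rho(L_{\A_+})$ at the base point. By \eqref{eq:triples}, this is the dimension of $T^+_{0,1}\cap T^-_{0,1}$, which is the complex dimension of $\ker(I_+-I_-)$. The same argument applies to $m$.
\end{proof}

The proof also describes the ambiguity of the potential. Two potentials define isomorphic germs if and only if their graphs are related by an isomorphism of standard squares. This generalizes the addition of the real part of a holomorphic function to a K\"ahler potential.

Since $K$ satisfies no differential equation, it can be modified with cutoff functions, even at points where both Poisson structures change rank. Here is one consequence.

\begin{corollary}
Let $x$ be a point of a generalized K\"ahler manifold, and let $r\ge0$ be an integer. There are arbitrarily $C^r$-small deformations of $(g,I_+,I_-)$, supported in arbitrarily small neighbourhoods of $x$, which are generalized K\"ahler, are real analytic in suitable coordinates near $x$, and have the same invariants $(\sigma_A,\sigma_B,k)$ at $x$.
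\end{corollary}

\begin{proof}
Let $K$ be a potential at $x$, let $K'$ be its Taylor polynomial of degree $r+2$, and let $\chi$ be a cutoff function equal to $1$ near $0$. As $c\to0$, the function $K+\chi(q/c)(K'-K)$ tends to $K$ in $C^{r+2}$. By \eqref{eq:Phi} and \eqref{eq:metric}, the tensors $g$ and $I_\pm$ are real analytic functions of the $2$-jet of the potential. Apply Theorem~\ref{thm:reconstruction} to the graph of the new potential.
\end{proof}

\section{A non-integrable generalized K\"ahler structure on $\C P^3$}\label{sec:example}

We finish with an example to which Theorems~\ref{thm:A} and~\ref{thm:B} apply but the integration theorem of \cite{AGJ} does not, even locally. It comes from a cubic surface with a singularity of type $A_4$.

\subsection{The Poisson structure}

On $\C^3$ with coordinates $(x,y,z)$, consider
\[
f=xy+xz^2+y^2z,\qquad \sigma=\iota_{df}(\del_x\wedge\del_y\wedge\del_z).
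\]
This is a holomorphic Poisson structure with Casimir $f$. Its coefficients have degree at most two, so it is a sum of wedge products of affine vector fields. It therefore extends to $\C P^3$.

Goto \cite[Theorem 5.2]{Goto} proved that for a holomorphic Poisson structure $\sigma$ on a compact K\"ahler manifold and all small $t$, the generalized complex structure with eigenbundle $\Gr(t\sigma)\oplus T_{0,1}$ is one of the two generalized complex structures of a generalized K\"ahler structure. Fix such a structure on $\C P^3$ with $t\ne0$, labelled so that the given one is $\J_A$. Gauge transformations and complex conjugation preserve the Lie algebroid of elements with real anchor. So by Proposition~\ref{prop:triples}, the cotangent algebroid of $\pi_A$ is isomorphic to the real Lie algebroid underlying the holomorphic cotangent algebroid $T^*_\sigma$.

\subsection{Its monodromy}

We use the obstruction of Crainic and Fernandes \cite[Lemma 3.6 and Theorem 4.1]{CF}. Suppose that the anchor of a Lie algebroid has a splitting over a leaf $\mathcal O$ whose curvature takes values in the centres of the isotropy algebras. If the algebroid is integrable, then the integrals of this curvature over the classes in $\pi_2(\mathcal O,x)$ form a discrete subgroup of the isotropy algebra at $x$.

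\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $p$ be the origin of $\C^3$, and let $U$ be an open neighbourhood of $p$. The functions
\[
u=x+yz-z^3,\qquad v=y+z^2,\qquad z
\]
are coordinates on $\C^3$ with Jacobian determinant $1$, and $f=uv+z^5$. For $c\ne0$, the components of $\{f=c\}\cap U$ are symplectic leaves of $\sigma|_U$, with symplectic form $\omega_c=\pm\,du\wedge dz/u$. The isotropy algebras along them are the lines $\C\,df$, and the section $df$ is central, hence flat.

The vector field $Y=\frac12u\del_u+\frac12v\del_v+\frac15z\del_z$ satisfies $Yf=f$ and $\Lie_Y\sigma=-\frac15\sigma$. So the covectors which annihilate $Y$ define a holomorphic splitting of the anchor along $\{f=c\}$. For holomorphic $1$-forms $\alpha,\alpha'$ which annihilate $Y$, the bracket of $T^*_\sigma$ satisfies
\[
[\alpha,\alpha'](Y)=(\Lie_Y\sigma)(\alpha,\alpha')=-\tfrac15\sigma(\alpha,\alpha').
\]
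Since $df(Y)=c$, the curvature of the splitting is $\pm\frac1{5c}\,\omega_c\otimes df$.

Let $z_0^5=c$ and $\nu=e^{2\pi i/5}$. For $j=1,\dots,4$, parametrize the chord from $z_0$ to $\nu^jz_0$ linearly by $s\in[0,1]$. It contains no other fifth root of $c$, so along it $c-z^5=s(1-s)h(s)^2$ for a smooth nowhere vanishing function $h$. The formula
\[
(s,\varrho)\longmapsto (u,v,z)=\big(h(s)\varrho,\ h(s)\bar\varrho,\ z(s)\big)
\]
maps the sphere $\{(s,\varrho)\in\R\times\C:|\varrho|^2=s(1-s)\}$ smoothly into $\{f=c\}$. These four spheres pass through the point $(0,0,z_0)$, and they lie in $U$ when $c$ is small. The integral of $\omega_c$ over the $j$th sphere is $\pm2\pi i\,z_0(\nu^j-1)$. So the group of periods of the curvature contains
\[
\frac{2\pi i\,z_0}{5c}\,(\nu^j-1)\,df,\qquad j=1,\dots,4.
\]
The numbers $\nu^j-1$ are linearly independent over $\mathbb Q$, and a subgroup of $\C$ of rank four is not discrete. Hence $T^*_\sigma|_U$ is not integrable, and neither is $\pi_A|_U$.

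In an integration as in \cite[Theorem 3.20]{AGJ}, one side of the double groupoid over $X_+$ is a Lie groupoid integrating $\A_+$. So no such integration exists over $U$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGJ} D. \'Alvarez, M. Gualtieri and Y. Jiang, \emph{Symplectic double groupoids and the generalized K\"ahler potential}, arXiv:2407.00831.

\bibitem{Arn} V. I. Arnold, \emph{Mathematical Methods of Classical Mechanics}, 2nd ed., Springer, 1989.

\bibitem{BG} M. Bailey and M. Gualtieri, \emph{Integration of generalized complex structures}, J. Math. Phys. 64 (2023), arXiv:1611.03850.

\bibitem{BGZ} F. Bischoff, M. Gualtieri and M. Zabzine, \emph{Morita equivalence and the generalized K\"ahler potential}, J. Differential Geom. 121 (2022), arXiv:1804.05412.

\bibitem{Blo} C. Blohmann, \emph{Removable presymplectic singularities and the local splitting of Dirac structures}, Int. Math. Res. Not. (2017), arXiv:1410.5298.

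\bibitem{BCWZ} H. Bursztyn, M. Crainic, A. Weinstein and C. Zhu, \emph{Integration of twisted Dirac brackets}, Duke Math. J. 123 (2004), 549--607.

\bibitem{BR} H. Bursztyn and O. Radko, \emph{Gauge equivalence of Dirac structures and symplectic groupoids}, Ann. Inst. Fourier 53 (2003), 309--337.

\bibitem{CaF} A. S. Cattaneo and G. Felder, \emph{Poisson sigma models and symplectic groupoids}, in Quantization of Singular Symplectic Quotients, Birkh\"auser, 2001, 61--93.

\bibitem{CF} M. Crainic and R. L. Fernandes, \emph{Integrability of Lie brackets}, Ann. of Math. 157 (2003), 575--620.

\bibitem{CM} M. Crainic and I. M\u{a}rcu\c{t}, \emph{On the existence of symplectic realizations}, J. Symplectic Geom. 9 (2011), 435--444.

\bibitem{Don} S. K. Donaldson, \emph{Holomorphic discs and the complex Monge--Amp\`ere equation}, J. Symplectic Geom. 1 (2002), 171--196.

\bibitem{FM} P. Frejlich and I. M\u{a}rcu\c{t}, \emph{On dual pairs in Dirac geometry}, Math. Z. 289 (2018), arXiv:1602.02700.

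\bibitem{GHR} S. J. Gates, C. M. Hull and M. Ro\v{c}ek, \emph{Twisted multiplets and new supersymmetric nonlinear $\sigma$-models}, Nuclear Phys. B 248 (1984), 157--186.

\bibitem{Goto} R. Goto, \emph{Deformations of generalized complex and generalized K\"ahler structures}, J. Differential Geom. 84 (2010); numbering as in arXiv:0705.2495.

\bibitem{Gua} M. Gualtieri, \emph{Generalized K\"ahler geometry}, Comm. Math. Phys. 331 (2014), 297--331.

\bibitem{Kar} M. V. Karasev, \emph{Analogues of the objects of Lie group theory for nonlinear Poisson brackets}, Math. USSR-Izv. 28 (1987), 497--527.

\bibitem{LRUZ} U. Lindstr\"om, M. Ro\v{c}ek, R. von Unge and M. Zabzine, \emph{Generalized K\"ahler manifolds and off-shell supersymmetry}, Comm. Math. Phys. 269 (2007), 833--849.

\bibitem{TZ} H.-H. Tseng and C. Zhu, \emph{Integrating Lie algebroids via stacks}, Compos. Math. 142 (2006), arXiv:math/0405003.

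\end{thebibliography}

\end{document}
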